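\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hyp}[thm]{Hypothesis}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{A dimension gap for every complex H\'enon map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zdunik \cite{zd1} proved that the measure of maximal entropy of a rational map has smaller dimension than the Julia set, except for power, Chebyshev and Latt\`es maps. We prove the corresponding statement for polynomial automorphisms of $\C^2$ of positive entropy, where there are no exceptions. No hyperbolicity is assumed. We also show that there are always saddle cycles whose Lyapunov exponents lie on either side of that of the measure. Following Jurga's approach to the Gauss map, we reduce the gap to the fluctuations of a single potential, and then to a comparison of periodic orbits.
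\end{abstract}

\maketitle

\section{Introduction}

Let $f:\C^2\to\C^2$ be a \emph{complex H\'enon map}, that is, a finite composition of maps
$$(x,y)\mapsto (p_i(x)-b_iy,\;x),$$
where $p_i$ is a polynomial of degree $d_i\geq2$ and $b_i\neq0$. It has degree $d=\prod d_i$ and constant Jacobian $b=\prod b_i$. Every polynomial automorphism of $\C^2$ of positive entropy is conjugate to such a map \cite{fm}. By the work of Bedford, Lyubich and Smillie \cite{bls}, $f$ has a unique measure of maximal entropy $\mu$. It is ergodic, its entropy is $h(\mu)=\log d$, and its support $J^*$ is the closure of the set of saddle periodic points, which we call \emph{saddles}. The set $J^*$ is contained in the Julia set $J$.

We will only consider ergodic measures $\nu$ which, like $\mu$, have one positive and one negative Lyapunov exponent. We write $\chi(\nu)$ for the positive one, and $\chi(q)$ when $\nu$ is carried by the orbit of a saddle $q$. By \cite{ly,bps}, the Hausdorff dimension of $\nu$ is
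\begin{equation}\label{young}
\dim\nu=h(\nu)\left(\frac1{\chi(\nu)}+\frac1{\chi(\nu)-\log|b|}\right).
\end{equation}
Clearly $\dim\mu\leq\dim J^*$. Our main result is that equality never occurs.

\begin{thm}\label{main}
For every complex H\'enon map there exists $c>0$ such that
$$\dim\mu\leq\dim J^*-c.$$
The same $c$ can be used throughout any compact family of maps with given degrees $d_i$.
\end{thm}

This will follow from a strict inequality for the pressure. By a \emph{horseshoe} we mean the orbit under $f$ of a compact hyperbolic set of saddle type on which an iterate of $f$ is conjugate to a full shift. Horseshoes are contained in $J^*$.

\begin{thm}\label{pressure}
For every complex H\'enon map and every real $t\neq0$ there is an ergodic measure $\nu$, carried by a horseshoe, such that
$$h(\nu)+t\chi(\nu)>\log d+t\chi(\mu).$$
In particular there are saddles $q_-$ and $q_+$ with $\chi(q_-)<\chi(\mu)<\chi(q_+)$.
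\end{thm}

The map $f$ is called \emph{hyperbolic} if $J$ is a hyperbolic set, in which case $J=J^*$.

\begin{cor}\label{full}
A hyperbolic complex H\'enon map has an ergodic measure of dimension $\dim J$ if and only if $|b|=1$.
\end{cor}

In one variable the dimension gap, and the existence of a cycle with larger exponent, are due to Zdunik \cite{zd1,zd2}. Her proof rests on a dichotomy from \cite{puz}. If $\log|f'|$ has positive asymptotic variance, its fluctuations produce hyperbolic sets of large dimension. If the variance is zero, then $\log|f'|$ is cohomologous to a constant, and analytic continuation of this relation shows that $f$ is exceptional. The second half does not carry over to $\C^2$, because the holonomy between unstable manifolds is defined only on a fractal set and need not extend holomorphically.

For hyperbolic H\'enon maps, Wolf \cite{wolf} showed that a measure of full dimension can exist only if $|b|=1$ or the logarithm of the unstable derivative is cohomologous to a constant. Corollary \ref{full} removes the second alternative. The closest earlier work is that of Cantat and Dujardin \cite{cd}. They proved that a slice of the forward Julia set is never a rectifiable curve. They also used a saddle with $\chi(q)>\chi(\mu)$, whose existence was known only in special cases, as an obstruction to all multipliers lying in one number field. Theorem \ref{pressure} always supplies such a saddle. We know of no earlier proof that every H\'enon map, or even every hyperbolic one, has two saddles with different exponents.

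Our plan comes from Jurga's proof \cite{jurga} of the dimension gap for the Gauss map. She interprets the gap as strict convexity of a function defined by the pressure, and therefore as a statement about the fluctuations of one potential. She then forces these fluctuations by showing that the potential cannot have the same average on three explicit periodic orbits. In our setting, the possibility to be excluded is the following.

\begin{hyp}\label{hyp}
There exists $\Lambda>1$ such that $\chi(q)=\log\Lambda$ for every saddle $q$.
\end{hyp}

Both steps need new arguments. Since $f$ need not be hyperbolic, we use no transfer operator, and we replace the variance by the first absolute moment of induced Birkhoff sums. Since the multipliers of an arbitrary map cannot be computed, we must also refute Hypothesis \ref{hyp} indirectly. We show that it forces the stable and unstable manifolds of a saddle, in their natural parametrisations, to cross with a determinant of constant modulus. Differentiating this relation shows that a Wronskian built from the Green function has removable singularities on the Julia set, and a contradiction then follows from Liouville's theorem.

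Several tools are borrowed. Expansions along homoclinic orbits were used to prove rigidity in \cite{dlvy,jx,cd}. Normal families of unstable parametrisations appear in \cite{bs8}, and their rescaling limits in \cite{cdup}. The construction of horseshoes is Katok's \cite{katok}.

Section 2 collects the facts that we quote. In section 3 we prove the inequality of Theorem \ref{pressure} for maps that do not satisfy Hypothesis \ref{hyp}, and in section 4 we show that no map satisfies it. The results above are deduced in section 5, and section 6 comments on the scope of the method.

\section{Preliminaries}

Throughout, $C$ and $c$ are positive constants which may change from line to line, and $\det(v,v')$ is the determinant of two vectors in $\C^2$.

\subsection{Green functions.} We refer to \cite{bs1,ho} for the following. The functions
$$G^{\pm}=\lim_{n\to\infty}d^{-n}\log^+\norm{f^{\pm n}}$$
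are continuous and plurisubharmonic, are pluriharmonic where they are positive, and satisfy $G^\pm\circ f^{\pm1}=dG^\pm$. We put $K^\pm=\{G^\pm=0\}$ and $K=K^+\cap K^-$. Then $K$ is compact and $\mu=dd^cG^+\wedge dd^cG^-$. We abbreviate $G^+$ to $G$.

The closure of $K^-$ in $\mathbb P^2$ meets the line at infinity only in the direction of the $x$-axis. Also $G-\log|x|$ tends to a constant as $|x|\to\infty$ with $|y|\leq|x|$. Thus the sets $K^-\cap\{G\leq c\}$ are compact, and by Cauchy's estimate there is $c_0>0$ such that
\begin{equation}\label{far}
C^{-1}e^{-G}\leq\norm{\partial G}\leq Ce^{-G}\qquad\text{on }K^-\cap\{G\geq c_0\}.
\end{equation}
Moreover, for each $c>0$ there are $C$ and an integer $N\geq1$ such that
\begin{equation}\label{near}
\norm{\partial G}\leq CG^{-N}\qquad\text{on }K^-\cap\{0<G\leq c\}.
\end{equation}
To see this, differentiate $G=d^{-n}G\circ f^n$, with $n$ chosen so that $c<d^nG\leq dc$.

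\begin{lma}\label{entire}
If $\gamma:\C\to K^-$ is holomorphic and not constant, then $G\circ\gamma$ is not harmonic.
\end{lma}

\begin{proof}
A non-negative harmonic function on $\C$ is constant. In that case $\gamma$ would take values in a compact set $K^-\cap\{G\leq c\}$.
\end{proof}

Exchanging $x$ and $y$ conjugates $f^{-1}$ to a H\'enon map, so each statement about $f$ has a counterpart for $f^{-1}$.

\subsection{Stable and unstable manifolds.} For the next result see \cite[\S9]{bls} and \cite[Lemma 5.1]{dl}.

\begin{prop}[Transverse intersections]\label{cross}
Let $q$ be a saddle. Every holomorphic disc on which $G$ is not harmonic meets $W^s(q)$ transversally at some point. The transverse homoclinic points of $q$ form a dense subset of $J^*$.
\end{prop}

We also need the laminar structure of the currents $dd^cG^\pm$ \cite[\S4, \S8]{bls}. There are two compact families of disjoint discs, consisting respectively of local unstable and local stable Pesin manifolds, such that each disc of one family crosses each disc of the other transversally. They carry non-zero measures $m^u$ and $m^s$ with
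$$\int[D]\,\textup{d}m^u(D)\leq dd^cG^-,\qquad\int[D']\,\textup{d}m^s(D')\leq dd^cG^+.$$
Uniformly laminar currents dominated in this way have continuous potentials, and their wedge product is obtained by intersecting their discs. Consequently
$$\iint[f^n(D)\cap D']\,\textup{d}m^u(D)\,\textup{d}m^s(D')\leq d^n\mu$$
for all $n\geq0$. Choosing a typical pair of discs gives the following.

\begin{prop}\label{laminar}
Let $Y$ be a Borel set with $\mu(Y)=1$. There are local Pesin manifolds $D^u$ and $D^s$ such that $G^+$ is not harmonic on $D^u$, $G^-$ is not harmonic on $D^s$, and for every $n\geq0$ all transverse intersections of $f^n(D^u)$ with $D^s$ belong to $Y$.
\end{prop}

\subsection{Hyperbolic maps.} The first assertion below is due to Dujardin \cite{du2}, and the second is in \cite{bs1}.

\begin{prop}\label{axiomA}
If $J^*$ is a hyperbolic set then $f$ is hyperbolic. If $f$ is hyperbolic and $|b|\leq1$, then all periodic points are saddles, apart from finitely many sinks.
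\end{prop}

The fixed points of $f^n$ correspond to the solutions of a cyclic system of equations $p_i(x_i)-b_ix_{i-1}-x_{i+1}=0$. This system has $d^n$ solutions counted with multiplicity, none of them at infinity, and its Jacobian is $-\det(I-Df^n)$. When all solutions are simple, the Euler--Jacobi formula \cite[Chapter 5]{gh} gives
\begin{equation}\label{index}
\sum_{f^nq=q}\frac1{\det(I-Df^n(q))}=0.
\end{equation}

\subsection{Pesin charts and horseshoes.} We recall the construction from \cite{katok}; see \cite{bls2} for the holomorphic setting. Let $\mathbb B$ be the open unit bidisc and let $\epsilon>0$ be small. For $\mu$-almost every point $x\in\C^2$ there is a complex affine chart $L_x$, measurable in $x$, which sends $0$ to $x$ and the two axes to $E^u(x)$ and $E^s(x)$. On $2\mathbb B$ the map $L_{fx}^{-1}fL_x$ is $\epsilon$-close in $C^1$ to its derivative $\mathrm{diag}(a(x),a'(x))$ at $0$. The numbers $\log|a|$ and $\log|a'|$ are within $\epsilon$ of the two exponents of $\mu$. The bounded function $\log|a|$ is measurably cohomologous to $\log\norm{Df|_{E^u}}$, so its integral is $\chi(\mu)$.

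Fix a chart $L$ and a set $Q$ of positive measure on which $L^{-1}L_x$ is sufficiently close to the identity. For $x\in Q\cap f^{-n}Q$, the \emph{strip} of length $n$ through $x$ is
$$\{y:\ y,f^ny\in L(\mathbb B)\text{ and }f^jy\in L_{f^jx}(\mathbb B)\text{ for }0<j<n\}.$$
Let $\pi_n(y)$ consist of the first coordinate of $L^{-1}f^ny$ and the second coordinate of $L^{-1}y$. The graph transform gives the following properties.
\begin{enumerate}
\item[(S1)] $\pi_n$ maps the strip biholomorphically onto $\mathbb B$, and $\pi_n(x)\in\frac12\mathbb B$.
\item[(S2)] On the strip, $Df^n$ preserves the horizontal cone and expands its vectors by $\prod_{j<n}|a(f^jx)|$, up to a factor bounded independently of $x$ and $n$.
\item[(S3)] Any finite collection of disjoint strips of length $n$ determines a horseshoe, coded by the full shift on these strips.
\end{enumerate}
The bound in (S2) holds because, in the $j$th chart, the distance to $0$ and the slope of the vector are exponentially small in $\min(j,n-j)$. Two strips of the same length which meet must coincide, since the two inverse branches of $\pi_n$ agree on an open set.

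\section{Maps that do not satisfy Hypothesis \ref{hyp}}

Write $\chi=\chi(\mu)$. Call a measurable family of norms $|\cdot|$ on the complex lines $E^u(x)$ \emph{homogeneous} if $|Df\,v|=e^\chi|v|$ for $\mu$-almost every $x$ and all $v\in E^u(x)$. The existence of such a norm plays the role of vanishing variance. The two lemmas of this section show that the inequality in Theorem \ref{pressure} holds whenever Hypothesis \ref{hyp} fails.

\begin{lma}\label{cob}
Suppose that for some $t\neq0$, every ergodic measure $\nu$ carried by a horseshoe satisfies $h(\nu)+t\chi(\nu)\leq\log d+t\chi$. Then there is a homogeneous norm.
\end{lma}

\begin{proof}
Put $\Phi=t(\log|a|-\chi)$ and $S_n=\sum_{j<n}\Phi\circ f^j$. Take finitely many points $x_i\in Q\cap f^{-n}Q$ with distinct strips. On the resulting horseshoe, consider the Bernoulli measure for $f^n$ with weights proportional to $e^{S_n(x_i)}$, and let $\nu$ be its average under $f$. By (S2),
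$$n\big(h(\nu)+t\chi(\nu)-t\chi\big)\geq\log\sum_ie^{S_n(x_i)}-C.$$
Our assumption therefore gives $\sum_ie^{S_n(x_i)}\leq Cd^n$.

On a strip of length $n$ we have $G^-\leq C$ and $G^+=d^{-n}G^+\circ f^n\leq Cd^{-n}$. Transport both functions to $\mathbb B$ by (S1) and apply the Chern--Levine--Nirenberg inequality. It shows that the part of the strip lying over $\frac12\mathbb B$ has $\mu$-measure at most $Cd^{-n}$. By (S2), $S_n$ varies by a bounded amount among points with the same strip. Hence
\begin{equation}\label{expmoment}
\int_{Q\cap f^{-n}Q}e^{S_n}\,\textup{d}\mu\leq C\qquad\text{for all }n\geq1.
\end{equation}

Let $F$ be the first return map to $Q$, let $R_k$ be the $k$th return time, and put $\Sigma_k=S_{R_k}$. Kac's formula gives $\int_Q\Sigma_k\,\textup{d}\mu=0$ and $\int_QR_k\,\textup{d}\mu=k$. For any integer $M\geq1$, (\ref{expmoment}) gives
$$\sum_{k\geq1}\int_Qe^{\Sigma_k-R_k/M}\,\textup{d}\mu=\sum_{n\geq1}e^{-n/M}\int_{Q\cap f^{-n}Q}e^{S_n}\,\textup{d}\mu\leq CM.$$
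Since $\Sigma_k^+\leq e^{\Sigma_k-R_k/M}+R_k/M$ and $\Sigma_k$ has mean zero,
$$\frac1M\sum_{k=1}^M\int_Q|\Sigma_k|\,\textup{d}\mu=\frac2M\sum_{k=1}^M\int_Q\Sigma_k^+\,\textup{d}\mu\leq C.$$

Thus the functions $W_M=\frac1M\sum_{k\leq M}\Sigma_k$ are bounded in $L^1$. By the ergodic theorem,
$$W_M-W_M\circ F=\Sigma_1-\tfrac1M\Sigma_M\circ F\longrightarrow\Sigma_1$$
almost everywhere. By Koml\'os' theorem \cite{komlos}, the Ces\`aro means of a subsequence of $(W_M)$ converge almost everywhere to a finite function $W$. Then $\Sigma_1=W-W\circ F$. Extend $W$ by setting $W(f^jx)=W(x)-S_j(x)$ for $x\in Q$ and $0\leq j<R_1(x)$. We obtain $\Phi=W-W\circ f$ almost everywhere. As $t\neq0$, the function $\log\norm{Df|_{E^u}}-\chi$ is a measurable coboundary, and rescaling the Euclidean norm gives the result.
\end{proof}

\begin{lma}\label{livsic}
If there is a homogeneous norm, then $\chi(q)=\chi$ for every saddle $q$.
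\end{lma}

\begin{proof}
Define a norm on $E^s$ by
\begin{equation}\label{dual}
|v^u|\,|v^s|=|\det(v^u,v^s)|,\qquad v^u\in E^u,\ v^s\in E^s.
\end{equation}
Then $Df$ multiplies this norm by $|b|e^{-\chi}$. Let $r^u$ and $r^s$ be the ratios of the two norms to the Euclidean norm. Choose a set $Z$ with $\mu(Z)>\frac12$ on which $\log r^u$ and $\log r^s$ are bounded. Let $Y$ be an invariant set of full measure, consisting of Lyapunov regular points at which these relations hold and whose forward and backward orbits visit $Z$ with frequency $\mu(Z)$. Take $D^u$ and $D^s$ from Proposition \ref{laminar}.

If $x,y\in Y\cap D^u$, there is $j\geq0$ such that $f^{-j}x$ and $f^{-j}y$ both lie in $Z$. We have
$$\frac{r^u(x)}{r^u(y)}=\frac{r^u(f^{-j}x)}{r^u(f^{-j}y)}\cdot\frac{\norm{Df^{-j}|_{E^u(x)}}}{\norm{Df^{-j}|_{E^u(y)}}}.$$
Backward iterates have bounded distortion on a local unstable manifold, so $\log r^u$ is bounded on $Y\cap D^u$. In the same way $\log r^s$ is bounded on $Y\cap D^s$.

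By Proposition \ref{cross}, $D^u$ meets $W^s(q)$ transversally and $D^s$ meets $W^u(q)$ transversally. Let $n$ be a large multiple of the period of $q$. By the inclination lemma, $f^n(D^u)$ meets $D^s$ at a point $y_n$, at an angle bounded away from zero, such that
$$\norm{Df^n|_{T_{f^{-n}y_n}D^u}}=e^{n(\chi(q)+o(1))}.$$
We have $y_n\in Y$. By (\ref{dual}) and the bound on the angle, $\log r^u(y_n)$ is bounded. So is $\log r^u(f^{-n}y_n)$, because $f^{-n}y_n\in Y\cap D^u$. The left hand side above is therefore comparable to $e^{n\chi}$, and $\chi(q)=\chi$.
\end{proof}

\section{Maps that satisfy Hypothesis \ref{hyp}}

The aim of this section is to show that there are no such maps.

\begin{prop}\label{none}
No complex H\'enon map satisfies Hypothesis \ref{hyp}.
\end{prop}

We assume for the whole section that $f$ satisfies the hypothesis. It passes to iterates and to the inverse, so we may also assume that $|b|\leq1$.

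Given a saddle $p$, replace $f$ by an iterate which fixes it, and let $d$, $b$ and $\Lambda$ refer to this iterate. Let $\lambda$ and $\kappa$ be the unstable and stable multipliers, so that $|\lambda|=\Lambda$ and $\lambda\kappa=b$. There are injective holomorphic immersions $\phi,\psi:\C\to\C^2$ onto $W^u(p)$ and $W^s(p)$ such that
$$f(\phi(z))=\phi(\lambda z),\qquad f(\psi(\tau))=\psi(\kappa\tau),\qquad\det(\phi'(0),\psi'(0))=1.$$
Define
$$A(z,\tau)=\det(\phi'(z),\psi'(\tau)),\qquad\T=\{(z,\tau):\phi(z)=\psi(\tau),\ A(z,\tau)\neq0\}.$$
Thus $\T$ parametrises $p$ and its transverse homoclinic points. Both $\T$ and $A|_\T$ are invariant under $(z,\tau)\mapsto(\lambda z,\kappa\tau)$. We also put
$$u=G\circ\phi,\qquad U=\{u>0\},\qquad X=\partial U,\qquad\delta=\frac{\log d}{\log\Lambda}.$$
The function $u$ is subharmonic, $u(\lambda z)=d\,u(z)$, and $\{u=0\}=\phi^{-1}(K)$. Its Riesz measure $m$ has support $X$, which is non-empty by Lemma \ref{entire}.

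The proof rests on four lemmas. The first shows that $\phi$ behaves uniformly along $X$.

\begin{lma}\label{bounds}
The following hold for every saddle $p$.
\begin{enumerate}
\item $|A|=1$ on $\T$.
\item For each $R$, the map $\phi$ and each of its derivatives are bounded on the $R$-neighbourhood of $\phi^{-1}(K)$, and likewise for $\psi$. Also $u\leq C\dist(\cdot,X)^\delta$.
\item $\norm{\phi'(z)},\norm{\psi'(\tau)}\geq c$ for $(z,\tau)\in\T$, and $\norm{\phi'}\geq c$ on $X$.
\item $cr^\delta\leq m(B(z,r))\leq Cr^\delta$ for all $z\in X$ and $r>0$.
\end{enumerate}
\end{lma}

The second allows us to avoid some resonances.

\begin{lma}\label{choice}
The saddle $p$ and the iterate can be chosen so that $\lambda\neq d^2/b$ and at least one of the following holds:
\begin{itemize}
\item[(a)] $A$ takes finitely many values on $\T$;
\item[(b)] $\kappa\notin\R$, and $\kappa\neq\bar\lambda^{-j}$ for all $j\geq1$.
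\end{itemize}
\end{lma}

We now differentiate the relation $|A|=1$. A \emph{frame} is a holomorphic map $E$ from an open subset of $\C$ to $\C^2$ with $\det(\phi',E)=1$. Put $\phi_\epsilon=\phi+\epsilon E$. If $(z_0,\tau_0)\in\T$, the equation $\phi_\epsilon(z)=\psi(\tau)$ has a unique nearby solution $(z_\epsilon,\tau_\epsilon)$ for small $\epsilon$. Define
$$\beta_E(z_0,\tau_0)=\frac{\textup{d}}{\textup{d}\epsilon}\Big|_{\epsilon=0}\log\det(\phi_\epsilon'(z_\epsilon),\psi'(\tau_\epsilon)).$$
The derivatives of $z_\epsilon$ and $\tau_\epsilon$ at $0$ are $-\det(E,\psi')/A$ and $1/A$. Hence
\begin{equation}\label{beta}
\beta_E=\frac{\det(E',\psi')}{A}+\frac{\det(\phi',\psi'')-\det(E,\psi')\det(\phi'',\psi')}{A^2}.
\end{equation}
Any other frame has the form $E+g\phi'$ with $g$ holomorphic, and (\ref{beta}) gives
\begin{equation}\label{gauge}
\beta_{E+g\phi'}(z_0,\tau_0)=\beta_E(z_0,\tau_0)+g'(z_0).
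\end{equation}

\begin{lma}\label{frame}
Let $p$ be as in Lemma \ref{choice}. There is an entire frame $E$ such that $\beta_E=0$ on $\T$ and
\begin{equation}\label{inv}
Df(\phi(z))E(z)=\kappa E(\lambda z)\qquad\text{for all }z\in\C.
\end{equation}
\end{lma}

\begin{lma}\label{tangent}
This frame satisfies $\partial G_{\phi(z)}(E(z))=0$ for all $z\in U$.
\end{lma}

\subsection{Proof of Lemma \ref{bounds}}

Let $(z,\tau)\in\T$ and $x=\phi(z)$. The orbit of $x$, together with $p$, lies in a compact locally maximal hyperbolic set. Write $n=n_1+n_2$ with $n_1=\lfloor n/2\rfloor$. The points $f^{-n_1}x$ and $f^{n_2}x$ are exponentially close to $p$. For large $n$, the closing lemma gives a saddle $q_n=f^nq_n$ which follows the orbit segment between them with an error exponentially small in $n$.

Let $\lambda_n$ be the unstable eigenvalue of $Df^n(q_n)$, and trivialise $E^u$ near $p$ by the linear form $\ell=\det(\cdot,\psi'(0))$. As $E^u$ is H\"older continuous on the hyperbolic set,
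$$\lambda_n=(1+o(1))\frac{\ell\big(Df^n\phi'(\lambda^{-n_1}z)\big)}{\ell\big(\phi'(\lambda^{-n_1}z)\big)}=(1+o(1))\,\lambda^n\,\ell\big(\phi'(\lambda^{n_2}z)\big).$$
The direction of $\phi'(\lambda^{n_2}z)$ tends to $E^u(p)$, and $\psi'(\kappa^{n_2}\tau)\to\psi'(0)$. So the last factor is asymptotic to $A(\lambda^{n_2}z,\kappa^{n_2}\tau)=A(z,\tau)$. Therefore
\begin{equation}\label{mult}
\lambda_n/\lambda^n\longrightarrow A(z,\tau).
\end{equation}
Since $|\lambda_n|=\Lambda^n$, this proves (1).

Next we claim that the derivative of $\phi:\C\to\mathbb P^2$ is bounded in the Fubini--Study metric. If not, the Brody--Zalcman lemma provides $z_j\in\C$ and $r_j\to0$ such that $\phi(z_j+r_j\zeta)$ converges locally uniformly to a non-constant curve $\gamma:\C\to\overline{K^-}$. By Hurwitz's theorem, $\gamma$ either avoids the line at infinity or lies in it. The latter is impossible, as $\overline{K^-}$ has only one point there. By Lemma \ref{entire} and Proposition \ref{cross}, $\gamma$ meets $\psi$ transversally. This intersection persists for large $j$, and gives points of $\T$ at which $r_jA$ has a non-zero limit. That contradicts (1).

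It follows that $\phi$, and hence $u$, is bounded on some uniform neighbourhood of $\phi^{-1}(K)$. The relation $u(\lambda z)=\Lambda^\delta u(z)$ then gives $u\leq C\dist(\cdot,\phi^{-1}(K))^\delta$ on $\C$. The compactness of the sets $K^-\cap\{G\leq c\}$ and Cauchy's estimate give (2) for $\phi$. The argument did not use $|b|\leq1$, so it applies to $\psi$ as well.

On $\T$ we have $1=|A|\leq\norm{\phi'}\norm{\psi'}$, and both factors are bounded above. Hence both are bounded below. By Proposition \ref{cross},
\begin{equation}\label{dense}
X\subset\overline{\{z:(z,\tau)\in\T\text{ for some }\tau\}},
\end{equation}
and (3) follows.

The upper bound in (4) follows from (2) and Jensen's formula. By (2) and (3), the maps $\phi(z+\cdot)$ with $z\in X$ form a normal family of entire curves in $K^-$, all of whose limits are non-constant. If there were $z_j\in X$ with $m(B(z_j,j))\leq1/j$, some limit would contradict Lemma \ref{entire}. Thus $m(B(z,R))\geq1/R$ for some $R$ and all $z\in X$. Multiplication by $\lambda$ preserves $X$ and multiplies $m$ by $\Lambda^\delta$, so the lower bound holds at all scales. \qed

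\subsection{Proof of Lemma \ref{choice}}

In this proof $d$, $b$ and $\Lambda$ refer to the original map. For a saddle $q=f^nq$, let $\lambda$ and $\kappa=b^n/\lambda$ be the eigenvalues of $Df^n(q)$. We wish to avoid the relations $\lambda=(d^2/b)^n$, $\kappa\in\R$ and $\kappa=\bar\lambda^{-j}$. Since $|\lambda|=\Lambda^n$, the last two imply respectively that
$$\lambda^2=(b^2\Lambda^2/|b|^2)^n\qquad\text{and}\qquad\lambda^{j+1}=(b\Lambda^{2j})^n,$$
where $j$ is determined by $|b|=\Lambda^{1-j}$. If some pair $(q,n)$ satisfies none of the three relations, we are done.

Otherwise there are an integer $l\geq1$ and constants $\omega_1,\omega_2,\omega_3$ such that every pair $(q,n)$ satisfies $\lambda^l=\omega_i^n$ for some $i$. Take any saddle $p=f^np$, with multiplier $\lambda$, and any point of the corresponding set $\T$. By (\ref{mult}) there are indices $i(k)$ with
$$\big(\omega_{i(k)}^n/\lambda^l\big)^k\longrightarrow A^l\qquad(k\to\infty).$$
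Among any four consecutive values of $k$, two have the same index. So for some $i$ and some $e\in\{1,2,3\}$ we have $i(k)=i(k+e)=i$ infinitely often. Then $(\omega_i^n/\lambda^l)^e=1$, and hence $A^{6l}=1$. Thus (a) holds for every saddle.

It remains to rule out that $\lambda=(d^2/b)^n$ for all pairs $(q,n)$. At the transverse homoclinic points of a saddle, the vectors $\phi'$ and $\psi'$ have norms bounded above and below, and their determinant has modulus one. An iterate of $f$ multiplies these vectors by the two multipliers. These estimates pass to the closure, so $J^*$ is a hyperbolic set by Proposition \ref{cross}. By Proposition \ref{axiomA} we may use (\ref{index}).

Let $n\to\infty$ through common multiples of the periods of all the sinks and of one saddle. Each sink contributes $1+o(1)$ to (\ref{index}). There are between $1$ and $d^n$ saddles, and all of them contribute the same non-zero number, which is $O(d^{-2n})$ because $|b|\leq1$. Whether or not there are sinks, the sum is non-zero for large $n$. This contradiction completes the proof. \qed

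\subsection{Proof of Lemma \ref{frame}}

We will use an elementary fact about sequences of holomorphic functions.

\begin{lma}\label{recursion}
Let $V$ be a disc centred at $0$, and let $\omega\in(0,1)$ not be an integer power of $\Lambda$. Suppose that $F_n$ are bounded holomorphic functions on $V$ with $F_{n+1}(z)=F_n(z/\lambda)+O(\omega^n)$ uniformly. Then there are constants $a_j$ such that, uniformly on $V$,
$$F_n(z)=\sum_{j\geq0,\ \Lambda^{-j}>\omega}a_j\lambda^{-jn}z^j+O(\omega^n).$$
\end{lma}

\begin{proof}
If $\Lambda^{-j}>\omega$, then $\lambda^{jn}$ times the $j$th Taylor coefficient of $F_n$ converges, with error $O((\Lambda^j\omega)^n)$. Remove these terms from $F_n$. By the Schwarz lemma, the substitution $z\mapsto z/\lambda$ contracts the supremum norm of the remainder by a factor smaller than $\omega$.
\end{proof}

\noindent\emph{Step 1: a normal form.} The components of $\phi'$ have no common zero, so an entire frame $E$ exists. Since $\det Df=\lambda\kappa$, there is an entire function $s$ with
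$$Df(\phi(z))E(z)=\kappa E(\lambda z)+\lambda s(z)\phi'(\lambda z).$$
Replacing $E$ by $E+g\phi'$ adds $g(z)-\kappa\lambda^{-1}g(\lambda z)$ to $s$. This operator multiplies $z^j$ by $1-\kappa\lambda^{j-1}$. Call $p$ \emph{resonant} if $\kappa\lambda^k=1$ for some $k\geq1$. Solving term by term, we arrange that $s=s_0z^{k+1}$ in the resonant case and that $s=0$ otherwise. In both cases $s'(z/\lambda)=\kappa s'(z)$.

In the local coordinates $(z,\eta)\mapsto\phi(z)+\eta E(z)$ at $p$, the map becomes
\begin{equation}\label{chart}
f(z,\eta)=\big(\lambda(z+s(z)\eta)+O(\eta^2),\ \kappa\eta+O(\eta^2)\big).
\end{equation}

\medskip
\noindent\emph{Step 2: nearby pieces of $W^u(p)$.} By Lemma \ref{bounds}(4) and (\ref{dense}) we can fix $(z_1,\tau_1)\in\T\setminus\{(0,0)\}$. Put $\epsilon_n=\tau_1\kappa^n\neq0$, and let $V$ be a small disc centred at $0$. By the inclination lemma, for large $n$ the piece of $W^u(p)$ through $\psi(\epsilon_n)$ is a graph $\eta=\gamma_n(z)$ over $V$, with $\gamma_n\to0$. Each graph is contained in the image of the previous one. Define holomorphic maps $\zeta_n:V\to\C$ and $\sigma_n:V\to V$ by
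$$\phi(\zeta_n(z))=\phi(z)+\gamma_n(z)E(z),\qquad f\big(\sigma_n(z),\gamma_n(\sigma_n(z))\big)=(z,\gamma_{n+1}(z)).$$
Then $\zeta_n'$ has no zeros, and $\zeta_{n+1}=\lambda\,\zeta_n\circ\sigma_n$.

By (\ref{chart}), $\norm{\gamma_{n+1}}_\infty\leq|\kappa|\norm{\gamma_n}_\infty(1+C\norm{\gamma_n}_\infty)$, so $\gamma_n=O(|\kappa|^n)$. It follows that $\sigma_n(z)=z/\lambda+O(|\kappa|^n)$. In particular $\sigma_n$ takes values in a fixed compact subset of $V$, where Cauchy's estimates apply. Below, $\theta$ denotes a constant in $(0,1)$ which may increase from line to line.

The functions $F_n=\kappa^{-n}\gamma_n$ satisfy $F_{n+1}(z)=F_n(z/\lambda)+O(|\kappa|^n)$. By Lemma \ref{recursion}, with $\omega$ close to $1$, they converge exponentially fast to a constant. The $\eta$-coordinate of $\psi(\epsilon_n)$ is $\epsilon_n(1+o(1))$, so this constant is $\tau_1$. Thus
\begin{equation}\label{gamma}
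\gamma_n=\epsilon_n(1+O(\theta^n)).
\end{equation}
Differentiating the first coordinate of (\ref{chart}) along the graph, we obtain
\begin{equation}\label{zeta}
\zeta_{n+1}'(z)=\zeta_n'(\sigma_n(z))\big(1-\epsilon_ns'(z/\lambda)+O(\theta^n|\kappa|^n)\big).
\end{equation}
Hence $|\zeta_n'|$ is bounded above and below, uniformly for large $n$. By Lemma \ref{recursion} again, $\zeta_n'$ converges exponentially fast to a constant $a_*\neq0$.

Put $\ell_n=\log(\zeta_n'/a_*)$, so that $\ell_n=O(\theta^n)$. Then $\ell_n(\sigma_n(z))=\ell_n(z/\lambda)+O(\theta^n|\kappa|^n)$. By (\ref{zeta}) and the identity $s'(z/\lambda)=\kappa s'(z)$, the functions $\ell_n+n\epsilon_ns'$ satisfy the assumption of Lemma \ref{recursion} with some $\omega$ slightly smaller than $|\kappa|$. Since they tend to zero,
\begin{equation}\label{ell}
\ell_n(z)=\sum_{j\geq1,\ \Lambda^{-j}\geq|\kappa|}a_j\lambda^{-jn}z^j-n\epsilon_ns'(z)+o(|\kappa|^n).
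\end{equation}

\medskip
\noindent\emph{Step 3: comparing determinants.} Let $(z_0,\tau_0)\in\T$ with $z_0\in V$, and write $A_0$ and $\beta_0$ for the values of $A$ and $\beta_E$ there. By (\ref{gamma}), the curve $\phi\circ\zeta_n$ differs from $\phi_{\epsilon_n}$ by $o(|\kappa|^n)$ in $C^1$ near $z_0$. It therefore meets $\psi$ transversally, near $\tau_0$, at a parameter $z=z_0+O(|\kappa|^n)$. This is another homoclinic intersection. Let $A_n$ be the value of $A$ at the corresponding point of $\T$. By the definition of $\beta_E$,
$$\zeta_n'(z)A_n=A_0\big(1+\beta_0\epsilon_n+o(|\kappa|^n)\big).$$
Also $\ell_n(z)=\ell_n(z_0)+o(|\kappa|^n)$. Thus $a_*A_n/A_0\to1$, and (\ref{ell}) gives
\begin{equation}\label{expansion}
\log\frac{a_*A_n}{A_0}=\tau_1\big(\beta_0+ns'(z_0)\big)\kappa^n-\sum_ja_jz_0^j\lambda^{-jn}+o(|\kappa|^n).
\end{equation}

As $|A_n|=|A_0|=1$, we have $|a_*|=1$, and the left hand side has zero real part. In case (a) of Lemma \ref{choice} it takes finitely many values and tends to zero, so it vanishes for large $n$.

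Recall that a finite sum $\sum_iP_i(n)w_i^n$, with polynomials $P_i$ and distinct $w_i$ of modulus at least $|\kappa|$, can be $o(|\kappa|^n)$ only if every $P_i$ is zero. In case (a) apply this to (\ref{expansion}). In case (b) apply it to the sum of (\ref{expansion}) and its complex conjugate, noting that none of the conjugate terms has base $\kappa$. In either case the coefficient of $\kappa^n$ in (\ref{expansion}) vanishes identically in $n$.

If $p$ is not resonant, this says that $\beta_0=0$. If $p$ is resonant, it says that $s'(z_0)=0$ and $\beta_0=a_kz_0^k/\tau_1$. Since we may take $z_0\neq0$, we get $s=0$. We then replace $E$ by $E+g\phi'$, where
$$g(z)=-\frac{a_kz^{k+1}}{(k+1)\tau_1}.$$
This leaves $s=0$ unchanged, and makes $\beta_0=0$ by (\ref{gauge}).

We now have (\ref{inv}), and $\beta_E=0$ at all points of $\T$ with $z_0\in V$. By (\ref{inv}), $f(\phi_\epsilon(z))=\phi_{\kappa\epsilon}(\lambda z)+O(\epsilon^2)$. As the Jacobian of $f$ is constant, this gives $\beta_E(z_0,\tau_0)=\kappa\beta_E(\lambda z_0,\kappa\tau_0)$. Hence $\beta_E=0$ on all of $\T$. \qed

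\subsection{Proof of Lemma \ref{tangent}}

\noindent\emph{Step 1: comparison with bounded frames.} For $x\in X$, choose a vector $e_x$ with $\det(\phi'(x),e_x)=1$ and $\norm{e_x}\leq C$. By Lemma \ref{bounds} there is $\rho>0$ such that $E_x=e_x/\det(\phi',e_x)$ is a frame on $B(x,2\rho)$, bounded independently of $x$. Write $E=E_x+g_x\phi'$ on this disc. We claim that
\begin{equation}\label{gbound}
|g_x'|\leq C\quad\text{on }B(x,\rho),\text{ uniformly in }x\in X.
\end{equation}

By (\ref{beta}) and Lemma \ref{bounds}, $\beta_{E_x}$ is uniformly bounded at the points of $\T$ with $z_0\in B(x,\rho)$. Since $\beta_E=0$, it follows from (\ref{gauge}) and (\ref{dense}) that $|g_x'|\leq C$ on $X\cap B(x,\rho)$.

Next, (\ref{inv}) shows that the holomorphic function $\kappa g_{\lambda x}(\lambda z)-\lambda g_x(z)$ is uniformly bounded for $|z-x|<2\rho/\Lambda$. Fix $l\geq2$ with $|\kappa|\Lambda^{l-1}\geq2$, and differentiate $l$ times to obtain
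$$\sup_{B(\lambda x,\rho)}|g_{\lambda x}^{(l)}|\leq\frac12\sup_{B(x,\rho)}|g_x^{(l)}|+C.$$
The supremum on the right is bounded for $|x|\leq1$, because $E$ is entire. By induction it is bounded for all $x\in X$.

Thus on $B(x,\rho)$ the function $g_x'$ is within a bounded distance of a polynomial of degree at most $l-2$. By Lemma \ref{bounds}(4), $X\cap B(x,\rho)$ contains $l-1$ points whose mutual distances are bounded below independently of $x$. The polynomial is bounded at these points, so Lagrange interpolation gives (\ref{gbound}).

\medskip
\noindent\emph{Step 2: a Wronskian.} Since $G$ is pluriharmonic where it is positive, the functions
$$w=\partial G_\phi(\phi')=\frac{\partial u}{\partial z},\qquad v=\partial G_\phi(E),\qquad H=v'w-vw'$$
are holomorphic on $U$. From $G\circ f=dG$ and (\ref{inv}) we get
\begin{equation}\label{scaling}
w(\lambda z)=\frac d\lambda\,w(z),\qquad v(\lambda z)=\frac d\kappa\,v(z),\qquad H(\lambda z)=\frac{d^2}{\lambda b}\,H(z).
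\end{equation}
Define $\alpha$ by $\Lambda^\alpha=d^2/(\Lambda|b|)$. As $|b|\leq1$, we have
\begin{equation}\label{alpha}
\alpha\geq2\delta-1.
\end{equation}

Write $r(z)=\dist(z,X)$. Suppose first that $z\in U$ and $\rho/(2\Lambda)\leq r(z)\leq\rho/2$, and let $x$ be a nearest point of $X$. With $v_x=\partial G_\phi(E_x)$ we have $v=v_x+g_xw$, and so
$$H=v_x'w-v_xw'+g_x'w^2.$$
Only the derivative of $g_x$ appears here. On $B(z,r(z)/2)$ the function $u$ is comparable to $u(z)$, by Harnack's inequality. On this disc $|w|\leq C$, and $|v_x|\leq Cu(z)^{-N}$ by (\ref{near}). Cauchy's estimate and (\ref{gbound}) give $|H(z)|\leq Cu(z)^{-N}$. Any point of $U$ can be brought into this range by a power of $\lambda$, so (\ref{scaling}) yields
\begin{equation}\label{Hbound}
|H|\leq Cr^\alpha\big(r^\delta/u\big)^N\qquad\text{on }U.
\end{equation}

\medskip
\noindent\emph{Step 3: $H=0$ if $\delta\geq1$.} The gradient estimate for positive harmonic functions gives $|w|\leq Cu/r$. By (\ref{alpha}) and (\ref{Hbound}),
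$$|Hw^N|\leq Cr^{\alpha+N(\delta-1)}\longrightarrow0\qquad\text{as }r\to0.$$
By Rad\'o's theorem, the extension of $Hw^N$ by zero outside $U$ is entire. It vanishes on $X$, which has no isolated points, so it is identically zero. Since $u$ is not constant on any component of $U$, we conclude that $H=0$.

\medskip
\noindent\emph{Step 4: $H=0$ if $\delta<1$.} By Lemma \ref{bounds}(4), the part of $X$ in any disc of radius $R$ can be covered by $C(R/\epsilon)^\delta$ discs of radius $\epsilon\leq R$. So $X$ has zero length, its complement is connected, and $U=\C\setminus X$.

We claim that $u\geq cr^\delta$. Otherwise, by scaling, there are $z_j$ with $1\leq r(z_j)\leq\Lambda$ and $u(z_j)\to0$. Let $x_j\in X$ be nearest to $z_j$. Along a subsequence, $\phi(x_j+\cdot)$ tends to a non-constant curve $\gamma$ in $K^-$, the sets $X-x_j$ tend locally to a closed set $X_\infty$, and $z_j-x_j$ tends to a point outside $X_\infty$. The covering property passes to $X_\infty$, so its complement is connected and dense. There $G\circ\gamma$ is harmonic and non-negative, and it has a zero. Hence $G\circ\gamma=0$, contrary to Lemma \ref{entire}.

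Now (\ref{Hbound}) reads $|H|\leq Cr^\alpha$. Locally the set $\{r<\epsilon\}$ has area $O(\epsilon^{2-\delta})$, and $\alpha>\delta-1$ by (\ref{alpha}). In particular $H$ is locally integrable. Take cut-off functions $\xi_\epsilon$ which vanish for $r\leq\epsilon$, equal $1$ for $r\geq2\epsilon$, and have gradient $O(1/\epsilon)$. On any bounded set,
$$\int|\bar\partial(\xi_\epsilon H)|\leq C\epsilon^{\alpha+1-\delta}\longrightarrow0.$$
By Weyl's lemma, $H$ extends to an entire function.

Suppose that $H\neq0$. By (\ref{scaling}), $H$ is a multiple of $z^j$, where $\lambda^j=d^2/(\lambda b)$, and so $j=\alpha$. If $j>0$, the bound $|H|\leq Cr^\alpha$ makes $H$ vanish on $X$, which is impossible. If $j=0$, then $\lambda=d^2/b$, which was excluded in Lemma \ref{choice}. Hence $H=0$.

\medskip
\noindent\emph{Step 5: $v=0$.} Since $H=0$, the ratio $v/w$ is constant on each component of $U$. The subharmonic function $u$ has finite order, so $U$ has finitely many components by the Denjoy--Carleman--Ahlfors theorem \cite[Chapter 8]{hayman}. By (\ref{scaling}), the finite set of values of $v/w$ is invariant under multiplication by $\lambda/\kappa$. As $|\lambda/\kappa|>1$, the only value is $0$. \qed

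\subsection{Proof of Proposition \ref{none}}

Let $p$ and $E$ be given by Lemmas \ref{choice} and \ref{frame}. By Lemma \ref{tangent}, on $U$ we have $\partial G_\phi=w\det(\cdot,E)$, and therefore $\norm{\partial G_\phi}=|w|\norm{E}$. If $u(z)\geq c_0$, then (\ref{far}) and (\ref{scaling}) give
\begin{equation}\label{decay}
\norm{E(\lambda^nz)}\leq C(\Lambda/d)^ne^{-(d^n-1)u(z)}\norm{E(z)}\qquad(n\geq1).
\end{equation}
In particular $\norm{E(\lambda z)}\leq C\norm{E(z)}$ at such points. The same inequality holds when $u(z)\leq c_0$, by (\ref{inv}), because $\phi(z)$ then lies in a fixed compact set.

So $E$ has polynomial growth, and by Liouville's theorem it is a polynomial map. By (\ref{decay}) it tends to zero along a sequence which tends to infinity. Hence $E=0$, which contradicts $\det(\phi',E)=1$. \qed

\section{Proof of Theorems \ref{main} and \ref{pressure}}

If the inequality in Theorem \ref{pressure} failed for some $t\neq0$, then Lemmas \ref{cob} and \ref{livsic} would give Hypothesis \ref{hyp}, contrary to Proposition \ref{none}. Since $h(\nu)\leq\log d$, the choices $t=1$ and $t=-1$ give measures with $\chi(\nu)>\chi(\mu)$ and $\chi(\nu)<\chi(\mu)$ respectively. On a horseshoe, periodic measures are dense and the exponent depends continuously on the measure. This provides $q_+$ and $q_-$, and proves Theorem \ref{pressure}.

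For Theorem \ref{main}, write (\ref{young}) as $\dim\nu=h(\nu)/\Psi(\chi(\nu))$, where
$$\Psi(x)=\left(\frac1x+\frac1{x-\log|b|}\right)^{-1},\qquad x>\max(0,\log|b|).$$
The function $\Psi$ is concave and has positive derivative. Apply Theorem \ref{pressure} with $t=-\Psi'(\chi(\mu))\dim\mu$. The resulting measure satisfies
$$h(\nu)>\Big(\Psi(\chi(\mu))+\Psi'(\chi(\mu))\big(\chi(\nu)-\chi(\mu)\big)\Big)\dim\mu\geq\Psi(\chi(\nu))\dim\mu.$$
Therefore $\dim J^*\geq\dim\nu>\dim\mu$.

Under a small perturbation of $f$ the horseshoe persists, and $\nu$ continues to a measure with the same entropy and a nearby exponent. By \cite{du1}, $\chi(\mu)$ is continuous in any family of H\'enon maps of constant degree. So the gap is locally bounded below, and hence is uniform on compact families. \qed

\medskip
\noindent\emph{Proof of Corollary \ref{full}.} Let $f$ be hyperbolic and put $\Phi=\log\norm{Df|_{E^u}}$ on $J$. Then $\dim J=t^u+t^s$, where $t^u$ and $t^s$ are the maxima of $h(\nu)/\chi(\nu)$ and of $h(\nu)/(\chi(\nu)-\log|b|)$. These maxima are attained exactly at the equilibrium states of $-t^u\Phi$ and $-t^s\Phi$ respectively; see \cite{wolf}. By (\ref{young}), an ergodic measure of full dimension exists if and only if these two states coincide.

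They do coincide if $|b|=1$. If they coincided with $|b|\neq1$, we would have $t^u\neq t^s$, and the H\"older function $\Phi$ would be cohomologous to a constant. This is impossible by Proposition \ref{none}. \qed

\section{Generalisations}

Lemma \ref{livsic} and Proposition \ref{none} show that $\log\norm{Df|_{E^u}}$ is never cohomologous to a constant $\mu$-almost everywhere, even through a function which is only measurable. For hyperbolic maps it follows that this potential has positive asymptotic variance for every H\"older Gibbs measure, and that the pressure of its multiples is strictly convex. Our argument gives no explicit value for the gap. No single value works for all maps, since $\dim J^*\to0$ for the maps $(x,y)\mapsto(x^2+c-y,x)$ as $|c|\to\infty$.

Some use of the geometry of $\C^2$ at infinity is unavoidable. The monomial automorphism $(x,y)\mapsto(x^2y,xy)$ of $(\C^*)^2$ preserves a holomorphic area form, all its saddles have the same exponent, and its measure of maximal entropy is Haar measure on a real torus. In that example the analogue of the decay estimate (\ref{far}) fails.

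It is natural to ask the same question for automorphisms of Markov cubic surfaces, where it is related to the dimension of the density of states of Sturmian Hamiltonians. The Fibonacci case was settled in \cite{dgy} by computing multipliers. We expect the Wronskian of section 4 to be useful there, but we make no claim about that setting.

\end{document}
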